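\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\D}{\mathcal{D}}
\newc\newcommand{\Dbar}{\overline{\mathcal{D}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[prop]{Question}
\newtheorem{ex}[prop]{Example}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Reconstruction and limits of sums of determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
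The reconstruction problem asks for a small circuit for a polynomial to which we have
only oracle access. Read-once determinants can be reconstructed efficiently. For sums,
even sums of much simpler polynomials, the known worst-case algorithms take time at least
exponential in the number of summands.

We show that a sum of $K$ read-once determinants in $n$ variables can be reconstructed in
randomized time $n^{O(\log(2K))}$, over every field and with no non-degeneracy assumption.
The same holds for read-$k$ determinants for every fixed $k$, and for all limits of such
sums. In particular, sums of polynomially many bounded-read determinants, branching programs
or formulas are learnable in quasi-polynomial time, and their border consists of polynomials
with circuits of quasi-polynomial size. We prove an analogous result for any summands whose
restrictions to $t$ variables depend on $O(t^2)$ parameters.

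The algorithm does not find the summands. It finds a system of differential equations of
order $O(\log(2K))$ satisfied by their sum, and solves it one variable at a time.
\end{abstract}

\section{Introduction}\label{sec:intro}

A basic problem in algebraic complexity theory is \emph{reconstruction}: given an oracle
for a polynomial that belongs to a known class, find a small arithmetic circuit for it.
A companion problem is \emph{debordering}: show that the limits of polynomials in the class
also have small circuits. For many classes, both problems are understood for a single member
and become much harder for a sum of members. The reason is cancellation. The sum can
hide the structure of every summand, and in a limit the summands need not even converge.

This article addresses both problems for sums of an unbounded number of determinants
in which each variable is read a bounded number of times.

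\subsection{Sums of bounded-read determinants}

Let $\F$ be a field, with algebraic closure $\Fbar$. A \emph{read-$k$ determinant} is a
polynomial
\[
  \det(A_0+x_1A_1+\dots+x_nA_n),\qquad \rank A_i\le k\quad (1\le i\le n),
\]
where the $A_i$ are square matrices over $\Fbar$ of any size, and $A_0$ is arbitrary. This includes
the determinant of a matrix in which each variable occurs in at most $k$ entries
\cite{AJ}. Such a polynomial has degree at most $k$ in each variable. Let $\D(n,k,K)$ be the set of
sums of at most $K$ read-$k$ determinants in $n$ variables, and let $\Dbar(n,k,K)$ be its Zariski closure.
Over $\mathbb{C}$ this is also the closure in the usual topology.

We count field operations at unit cost. If $\F$ is a small finite field, we make the usual
assumption that the oracle can be queried over an extension, over which the output is
then defined; cf. Section~\ref{sec:prelim}.

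\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $n,k,K$ and an oracle for a polynomial
$g\in\F[x_1,\dots,x_n]$ in $\Dbar(n,k,K)$, outputs with probability at least $2/3$ a
division-free arithmetic circuit for $g$. Its running time, and hence the size of the circuit, is
$(2nk)^{O(m)}$, where:

\noindent (a) $m=O\bigl(k^2\log^2(2k)\log(2K)\bigr)$, if the characteristic of $\F$ is zero or
greater than $k$, and

\noindent (b) $m=(2k)^{O(k)}\log(2K)$ in every characteristic.
\end{theorem}

\begin{cor}\label{cor:border}
Let $\F$ be algebraically closed and $k$ fixed. Every limit of sums of $\poly(n)$ read-$k$
determinants in $n$ variables has a circuit of size $n^{O(\log n)}$.
\end{cor}

By part (a), the time and size remain quasi-polynomial in characteristic zero when $k$ is polylogarithmic
and $K$ is quasi-polynomial in $n$. The class $\D(n,k,K)$ contains the sums of $K$ read-$k$ formulas
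of arbitrary depth, the multilinear depth-three circuits of top fan-in $K$, and the generating
polynomials of mixtures of $K$ determinantal point processes; cf. Section~\ref{sec:examples}.

\subsection{On earlier work}

Read-once formulas were reconstructed in polynomial time by Bshouty, Hancock and Hellerstein
\cite{BHH}. Aravind, Chatterjee, Ghosh, Gurjar, Raj and Saha \cite{ACGGRS} did the same for
read-once determinants, by solving the principal minor assignment problem. Chatterjee, Ghosh, Gurjar
and Raj \cite{CGGR} showed that read-once determinants are closed under limits; see
\cite[Section 4.5]{DL} for a survey. These results concern the case $k=K=1$.

For sums, the most studied subclass of $\D(n,1,K)$ is that of multilinear depth-three circuits.
The algorithms of Karnin and Shpilka \cite{KS}, Bhargava, Saraf and Volkovich \cite{BSV}, and
Peleg, Shpilka and Volk \cite{PSV} are efficient when $K$ is constant or grows very slowly.
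The debordering of depth-three circuits by Dutta, Dwivedi and Saxena \cite{DDS} is likewise for
constant $K$. A polynomial dependence on $K$ is known when the summands share a partition of the
variables, through read-once oblivious branching programs \cite{BBBKV,KlS}. It is also known for
several models under non-degeneracy assumptions, in the framework of Kayal and Saha \cite{KSa} and
Garg, Kayal and Saha \cite{GKS}, which derives learning algorithms from lower bounds.
We know of no earlier quasi-polynomial worst-case algorithm, or debordering, for sums of polynomially
many read-once determinants, or even read-once formulas.

Our result falls short of a polynomial bound. Moreover, the algorithm is \emph{improper}: unlike those
of \cite{ACGGRS,BSV,PSV}, it outputs a general circuit and not a member of the class.

\subsection{On more general summands}

The proof uses only one feature of a determinant, the one behind the lower bounds of
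Nechiporuk \cite{Nech} and Kalorkoti \cite{Kal}: as a polynomial in a few of its variables, it depends on
few parameters. Call $f\in\Fbar[x_1,\dots,x_n]$ \emph{$\kappa$-parametrized} if, for every nonempty
$T\subseteq[n]$, we can write
\[
   f=\Psi(x_T,z_1,\dots,z_\nu),\qquad \nu\le\kappa|T|^2,
\]
where $\Psi$ is a polynomial over $\Fbar$ and the $z_j$ are rational functions of the variables outside
$T$. No bound is placed on the complexity of $\Psi$ or of the $z_j$.

\begin{theorem}\label{thm:general}
Suppose that the characteristic of $\F$ is zero or greater than $d$. Let $g\in\F[x_1,\dots,x_n]$ lie in
the closure of the set of sums of at most $K$ $\kappa$-parametrized polynomials of individual degree at most $d$.
Given $n,d,\kappa,K$ and an oracle for $g$, a circuit for $g$ can be found with probability at least $2/3$ in
time $(2nd)^{O(m)}$, where
\[
   m=O\bigl(\kappa q^3\log^2(2\kappa q)\bigr),\qquad q=\lceil\log_2K\rceil+1 .
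\]
\end{theorem}

For example, each summand may be an \emph{arbitrary} polynomial, of polynomial degree, in polylogarithmically many
read-once determinants.

\subsection{On the proof}

The number of parameters adds up over the summands, so counting parameters directly says little
once $K$ exceeds $n$. We use a linear measure instead. Take disjoint sets $T$ and $U$ of variables, and form the
matrix of mixed derivatives of $g$, with rows given by all subsets of $T$ and columns by small subsets of
$U$. We take its rank over the field of rational functions. This measure is in the tradition of the partial
derivative method \cite{NW} and its skewed variant \cite{KNS}. For suitable $T$ and $U$ of size $O(\log(2K))$, the
rank is less than both dimensions of the matrix. This is a closed condition, so it also holds for limits.

A vanishing minor of this matrix is a differential equation for $g$, linear in its highest derivative.
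By differentiating it, we express every derivative of $g$ that involves all of $T\cup U$ through derivatives
that involve fewer variables. This step follows the classical ranking of derivatives in the theory of Riquier and Janet;
cf. \cite{Kolchin}. Thus the derivatives in fewer than $m=|T|+|U|$ variables form a closed system. Their values at one
generic point can be transported to any other point.

\subsection{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:deficient} defines the rank condition.
In Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}, and in Section~\ref{sec:general} we prove
Theorem~\ref{thm:general}. Section~\ref{sec:examples} gives examples and some open questions.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $x=(x_1,\dots,x_n)$. For $T\subseteq[n]$, let $x_T=(x_i)_{i\in T}$, and let
$L_T=\Fbar(x_i: i\notin T)$. For $\alpha\in\N^n$, let $|\alpha|=\sum_i\alpha_i$ and
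$\supp\alpha=\{i:\alpha_i\neq0\}$. The $i$-th unit vector is $e_i$. The coordinatewise order on $\N^n$ is denoted by
$\le$, and the lexicographic order by $\preceq$. The latter is a total order that is compatible with addition.
We order the subsets of $[n]$ lexicographically by their indicator vectors.

The \emph{Hasse derivatives} $g_\alpha$ of a polynomial $g$ are defined by
$g(x+\varepsilon)=\sum_\alpha g_\alpha(x)\varepsilon^\alpha$. They satisfy
\begin{equation}\label{eq:taylor}
  g_\gamma(x+\varepsilon)=\sum_\delta\binom{\gamma+\delta}{\gamma}\,g_{\gamma+\delta}(x)\,\varepsilon^\delta,
  \qquad\text{where } \binom{\gamma+\delta}{\gamma}=\prod_i\binom{\gamma_i+\delta_i}{\gamma_i}.
\end{equation}
If $g$ has individual degree at most $d$, then $g_\alpha=0$ whenever some $\alpha_i>d$. We always assume
$d\ge1$.

\medskip\noindent\textbf{Convention.} An algorithm with parameters $n,d,m$ is given a set $\Sigma\subseteq\F$ of
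$3(4nd)^{m+1}$ elements. If $\F$ is too small, we replace it by a finite extension that contains such a set.

\medskip
We use three standard results.
\begin{enumerate}
\item A nonzero polynomial of degree $D$ vanishes at a uniformly random point of $\Sigma^n$ with probability
at most $D/|\Sigma|$ \cite{Schwartz}.
\item The determinant and adjugate of a matrix over a commutative ring can be computed with polynomially many
ring operations \cite{Berk}.
\item Suppose that a circuit of size $s$ with divisions computes a polynomial of degree at most $D$ in $n$ variables,
and that we are given a point at which every divisor is defined and nonzero. Then a division-free circuit
for this polynomial can be constructed in time $\poly(s,n,D)$ \cite{Strassen}.
\end{enumerate}

\section{Deficient polynomials}\label{sec:deficient}

Fix a bound $d$ on the individual degree. Define the set $P$ of \emph{step sizes} as follows. In characteristic zero,
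$P=\{1\}$. In characteristic $p$, $P$ is the set of powers of $p$ that are at most $d$. So $P=\{1\}$ also when $p>d$,
and the reader may wish to keep this case in mind. Let $w=\max P$.

Fix positive integers $t,u,q$, and let $m=t+u$. Given $S\subseteq[n]$ of size $m$, let $T$ consist of its first $t$
elements, and let $U=S\setminus T$. Given $\pi\in P^S$ and $A\subseteq S$, put $\pi_A=\sum_{i\in A}\pi_ie_i$. For a
polynomial $g$, define the matrix
\[
   H_{S,\pi}(g)=\bigl(g_{\pi_A+\pi_B}\bigr)_{A,B},\qquad A\subseteq T,\quad B\subseteq U,\ |B|\le q .
\]
Its entries are polynomials in all of $x_1,\dots,x_n$. Its rows and columns are listed in lexicographic order. It has $2^t$ rows and
at least $\binom uq$ columns.

We say that a polynomial $g$ of individual degree at most $d$ is \emph{$(t,u,q)$-deficient} if, for all $S$ and $\pi$,
\[
   \rank_{\Fbar(x)}H_{S,\pi}(g)<\min\Bigl\{2^t,\binom uq\Bigr\}.
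\]

\begin{prop}\label{prop:closed}
The $(t,u,q)$-deficient polynomials form a Zariski-closed subset of the space of polynomials over $\Fbar$ of individual
degree at most $d$.
\end{prop}

\begin{proof}
The condition says that certain minors vanish identically in $x$. The coefficients of these minors are polynomials in the
coefficients of $g$.
\end{proof}

To bound the rank, let $V(f;T,j)$ denote the $L_T$-linear span, inside $L_T[x_T]$, of the derivatives $f_\gamma$ with
$|\gamma|\le j$ and $\supp\gamma\cap T=\emptyset$.

\begin{prop}\label{prop:subadditive}
If $g=f^{(1)}+\dots+f^{(K)}$, then
\[
   \rank H_{S,\pi}(g)\le\sum_{l=1}^K\dim_{L_T}V(f^{(l)};T,wq).
\]
\end{prop}

\begin{proof}
Each $g_{\pi_B}$ lies in the sum of the spaces $V(f^{(l)};T,wq)$. Hasse derivatives in the variables $x_T$ are
$L_T$-linear, and $(g_{\pi_B})_{\pi_A}=g_{\pi_A+\pi_B}$ because $A$ and $B$ are disjoint. So every $L_T$-linear relation among the
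$g_{\pi_B}$ is also a relation among the columns of $H_{S,\pi}(g)$.
\end{proof}

\section{Reconstruction of sums of determinants}\label{sec:proof}

We now prove Theorem~\ref{thm:main}, by showing that sums of determinants are deficient and that deficient polynomials can be
reconstructed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=k$, and choose $t,u,q$ as in Theorem~\ref{thm:rank} below. By that theorem, every polynomial in $\D(n,k,K)$ is
$(t,u,q)$-deficient. By Proposition~\ref{prop:closed}, so is $g$. Now apply Theorem~\ref{thm:learn} below, with
$m=t+u=(\lambda w+\Lambda^w)q$. Here $\lambda=O(\log(2k))$, $\Lambda=O(k^2\log^2(2k))$ and $q=O(\log(2K))$. In case (a) we have $w=1$,
and in case (b) we have $w\le k$. This gives the stated bounds on $m$.
\end{proof}

Corollary~\ref{cor:border} follows, since the algorithm succeeds with positive probability.

\subsection{Sums of determinants are deficient}

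\begin{theorem}\label{thm:rank}
Let $d=k$. Let $\lambda$ be the least positive integer with $2^\lambda\ge15k^2\lambda^2$, and put
\[
  \Lambda=15k^2\lambda^2,\qquad q=\lceil\log_2K\rceil+1,\qquad t=\lambda wq,\qquad u=\Lambda^wq .
\]
Then every polynomial in $\D(n,k,K)$ is $(t,u,q)$-deficient.
\end{theorem}

We need two lemmas. The first is the usual Schur complement.

\begin{lemma}\label{lem:schur}
Let $f=\det(A_0+\sum_ix_iA_i)$ be nonzero, let $T\subseteq[n]$, and let $\rho=\sum_{i\in T}\rank A_i$. Then
\[
   f=h\cdot\det(I+YZ),
\]
where $h\in L_T$, $Z$ is a $\rho\times\rho$ matrix over $L_T$, and $Y$ is a diagonal matrix whose diagonal entries have the form
$x_i-b_i$, with $i\in T$ and $b_i\in\Fbar$.
\end{lemma}

\begin{proof}
Choose $b\in\Fbar^T$ such that $f$ remains nonzero after the substitution $x_T=b$. Let $M$ be the matrix $A_0+\sum_ix_iA_i$ after this
substitution; it is invertible over $L_T$. Write each $A_i$, $i\in T$, as a sum of $\rank A_i$ matrices of rank one. This gives
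$\sum_{i\in T}(x_i-b_i)A_i=Q_1YQ_2$, with $Q_1,Q_2$ constant and $Y$ as stated. Hence
$f=\det(M+Q_1YQ_2)=\det M\cdot\det(I+YQ_2M^{-1}Q_1)$.
\end{proof}

\begin{lemma}\label{lem:minors}
If $f$ is a read-$k$ determinant, then
\[
   \dim V(f;T,j)\le\sum_{i=0}^j\binom{k|T|}{i}^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $f\neq0$, and write it as in Lemma~\ref{lem:schur}, with $\rho\le k|T|$. The substitution
$x_i\mapsto x_i+\varepsilon_i$, $i\notin T$, defines a ring homomorphism $L_T\to L_T[[\varepsilon]]$. It sends $h$ to a
series $h(\varepsilon)$, and $Z$ to $Z+E$, where the entries of $E$ have no constant term in $\varepsilon$. Extended to $L_T[x_T]$,
it sends $f$ to $\sum_\gamma f_\gamma\varepsilon^\gamma$, where $\gamma$ ranges over the vectors supported outside $T$. Therefore
\[
   \sum_\gamma f_\gamma\varepsilon^\gamma
   =h(\varepsilon)\det\bigl((I+YZ)+YE\bigr)
   =h(\varepsilon)\sum_{\substack{R,C\subseteq[\rho]\\|R|=|C|}}\det E[R,C]\cdot\varphi_{R,C}.
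\]
The second equality is the Laplace expansion of the determinant of a sum. Here
\[
   \varphi_{R,C}=\pm\Bigl(\prod_{r\in R}Y_{rr}\Bigr)\det(I+YZ)\bigl[[\rho]\setminus R,\ [\rho]\setminus C\bigr]\in L_T[x_T]
\]
does not depend on $\varepsilon$. The series $h(\varepsilon)\det E[R,C]$ has coefficients in $L_T$, and has no term of degree less than $|R|$.
So each $f_\gamma$ with $|\gamma|\le j$ lies in the $L_T$-span of the $\varphi_{R,C}$ with $|R|=|C|\le j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $g\in\D(n,k,K)$. We use the inequalities $\binom Ni^2\le\binom{2N}{2i}$ and, for $1\le s\le N$,
$\sum_{i\le s}\binom Ni\le(eN/s)^s$. By Proposition~\ref{prop:subadditive} and Lemma~\ref{lem:minors},
\[
   \rank H_{S,\pi}(g)\le K\sum_{i\le2wq}\binom{2kt}{i}\le K(ek\lambda)^{2wq}
   <\bigl(2e^2k^2\lambda^2\bigr)^{wq}<\Lambda^{wq},
\]
since $K<2^q$ and $2e^2<15$. On the other hand, $2^t=(2^\lambda)^{wq}\ge\Lambda^{wq}$ and $\binom uq\ge(u/q)^q=\Lambda^{wq}$.
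\end{proof}

\subsection{Deficient polynomials can be reconstructed}

\begin{theorem}\label{thm:learn}
Let $m=t+u$. Given $n,d,t,u,q$ and an oracle for a $(t,u,q)$-deficient polynomial $g\in\F[x]$ of individual degree at most $d$, a
division-free circuit for $g$ can be found with probability at least $2/3$ in time $(2nd)^{O(m)}$.
\end{theorem}

Fix such a polynomial $g$, and write $H=H_{S,\pi}(g)$. A \emph{pivot} for $(S,\pi)$ consists of a row $A^*$, a column $B^*$, a set
$\mathcal A$ of rows preceding $A^*$, and a set $\mathcal B$ of columns preceding $B^*$, with $|\mathcal A|=|\mathcal B|$, such that
\[
   \Delta_{S,\pi}:=\det H[\mathcal A,\mathcal B]\neq0
   \qquad\text{and}\qquad
   \det H[\mathcal A\cup\{A^*\},\,\mathcal B\cup\{B^*\}]=0
\]
as polynomials. The sets $\mathcal A$ and $\mathcal B$ may be empty, in which case $\Delta_{S,\pi}=1$.

The first lemma says that pivots can be read off at a random point.

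\begin{lemma}\label{lem:pivots}
Let $a\in\Sigma^n$ be uniformly random. From the values $g_\alpha(a)$, $|\supp\alpha|\le m$, one can compute in time $(2nd)^{O(m)}$
a candidate pivot for every $(S,\pi)$. With probability at least $2/3$, all candidates are pivots and satisfy $\Delta_{S,\pi}(a)\neq0$.
\end{lemma}

The second lemma says that the derivatives in fewer than $m$ variables form a closed system. Let
$\mathcal R=\F[x][\Delta^{-1}]$, where $\Delta$ is the product of all the $\Delta_{S,\pi}$.

\begin{lemma}\label{lem:recurrence}
Let $|S|=m$, and suppose that a pivot is given for each $\pi\in P^S$. One can construct in time $(d+1)^{O(m)}$ a circuit with divisions that
computes in $\mathcal R$ all $g_\alpha$ with $\supp\alpha=S$ from the $g_\gamma$ with $\supp\gamma\subsetneq S$. Every divisor in this
circuit is one of the $\Delta_{S,\pi}$ or a nonzero constant.
\end{lemma}

We deduce the theorem first, and prove the lemmas afterwards.

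\begin{proof}[Proof of Theorem~\ref{thm:learn}]
If $n<m$, we interpolate $g$ from $(d+1)^n$ values. So assume that $n\ge m$.

Pick $a\in\Sigma^n$ at random. For each $S$ of size $m$, interpolate the restriction of $g$ to $a+\F^S$. This gives the values
$g_\alpha(a)$ for all $\alpha$ with $|\supp\alpha|\le m$. Apply Lemma~\ref{lem:pivots}, and assume that it succeeds. Then $\Delta(a)\neq0$.

Let $y_1,\dots,y_n$ be the inputs of the circuit to be built. For $0\le i\le n$, put
\[
   x^{(i)}=(y_1,\dots,y_i,a_{i+1},\dots,a_n),\qquad
   J_i=\bigl(g_\alpha(x^{(i)})\ :\ \alpha\in\{0,\dots,d\}^n,\ |\supp\alpha|<m\bigr).
\]
The polynomial $\Delta(x^{(i)})\in\F[y]$ takes the nonzero value $\Delta(a)$ at $y=a$. So the substitution $x=x^{(i)}$ is a ring
homomorphism from $\mathcal R$ to $\F(y)$, and the circuits of Lemma~\ref{lem:recurrence} remain valid under it.

The list $J_0$ consists of known constants. Suppose that $J_{i-1}$ has been computed. Using Lemma~\ref{lem:recurrence} for every $S$, we obtain
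$g_\alpha(x^{(i-1)})$ for all $\alpha$ with $|\supp\alpha|=m$. By \eqref{eq:taylor},
\[
   g_\alpha(x^{(i)})=\sum_{j=0}^{d-\alpha_i}\binom{\alpha_i+j}{j}\,g_{\alpha+je_i}(x^{(i-1)})\,(y_i-a_i)^j .
\]
If $|\supp\alpha|<m$, then $|\supp(\alpha+je_i)|\le m$, so every term on the right is available. This computes $J_i$. Finally,
the entry of $J_n$ with $\alpha=0$ is $g(y)$.

Each of the $n$ stages uses $n^m(d+1)^{O(m)}$ gates. Every divisor is a nonzero constant or a polynomial $\Delta_{S,\pi}(x^{(i)})$, and is
therefore nonzero at $y=a$. As $\deg g\le nd$, the divisions can be eliminated within the stated time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pivots}]
An \emph{initial submatrix} of $H$ consists of an initial segment of the rows and an initial segment of the columns. For each $(S,\pi)$ and
each initial submatrix of positive rank, fix a nonzero minor of maximum size. There are at most $n^md^m$ pairs $(S,\pi)$, and at most $2^m$
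nonempty initial submatrices for each pair. Each minor has degree at most $2^mnd$. So the product of the chosen minors has degree at most
$(4nd)^{m+1}$. With probability at least $2/3$ it does not vanish at $a$. Then every initial submatrix has the same rank at $a$ as over $\F(x)$.
Assume that this is the case.

Since $g$ is deficient, both the rows and the columns of $H$ are linearly dependent. Let $A^*$ be the first row that lies in the span of the earlier rows, and
let $B^*$ be the first such column. These are determined by ranks of initial submatrices, so they can be found from $H(a)$.

Let $H'$ be the initial submatrix that ends with $A^*$ and $B^*$, and let $H''$ be obtained from it by deleting the last row and the last column.
The last row of $H'$ is a combination of its other rows, and the last column is a combination of the other columns. Hence $\rank H'=\rank H''$ over $\F(x)$.
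Choose a nonsingular submatrix of $H''(a)$ of maximum size, with rows $\mathcal A$ and columns $\mathcal B$. Then $\Delta_{S,\pi}(a)\neq0$ and
$|\mathcal A|=\rank H''=\rank H'$. So the bordered minor, which is a minor of $H'$ of size $|\mathcal A|+1$, vanishes identically.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:recurrence}]
We compute the $g_\alpha$, $\alpha\in\{1,\dots,d\}^S$, in lexicographic order. Fix $\alpha$. For $i\in S$, let $\pi_i$ be the largest element of $P$
that divides $\alpha_i$. Take the pivot for $(S,\pi)$, and put $\beta=\pi_{A^*}+\pi_{B^*}$. Then $\beta\le\alpha$. Moreover, $\binom\alpha\beta\neq0$ in $\F$.
This is clear in characteristic zero. In characteristic $p$, by Lucas's theorem, $\binom{\alpha_i}{\pi_i}$ is congruent to the lowest nonzero base-$p$ digit of $\alpha_i$.

Expanding the bordered minor gives the identity
\begin{equation}\label{eq:pde}
   g_\beta=\frac{H[A^*,\mathcal B]\cdot\adj\bigl(H[\mathcal A,\mathcal B]\bigr)\cdot H[\mathcal A,B^*]}{\det H[\mathcal A,\mathcal B]} .
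\end{equation}
Each entry on the right has the form $g_\gamma$ with $\gamma=\pi_A+\pi_B$, where $A\preceq A^*$, $B\preceq B^*$ and $(A,B)\neq(A^*,B^*)$. Hence
$\gamma\prec\beta$ and $\supp\gamma\subseteq S$.

Now substitute $x_i+\varepsilon_i$ for $x_i$, $i\in S$, in \eqref{eq:pde}, and work in the ring
\[
   \mathcal R'=\mathcal R[\varepsilon_i:i\in S]\big/\bigl(\varepsilon_i^{\alpha_i-\beta_i+1}:i\in S\bigr).
\]
The denominator becomes a unit of $\mathcal R'$, since its constant term is $\Delta_{S,\pi}$. By \eqref{eq:taylor}, the coefficient of
$\varepsilon^{\alpha-\beta}$ on the left is $\binom\alpha\beta g_\alpha$.

The coefficients of an entry $g_\gamma(x+\varepsilon)$ on the right are integer multiples of the $g_{\gamma+\delta}$ with $\delta\le\alpha-\beta$. For these,
\[
   \gamma+\delta\prec\beta+\delta\preceq\alpha,\qquad \supp(\gamma+\delta)\subseteq S .
\]
So $g_{\gamma+\delta}$ is zero (if some coordinate exceeds $d$), or is an input (if the support is a proper subset of $S$), or has already been computed.
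We can therefore evaluate the right side in $\mathcal R'$, take the coefficient of $\varepsilon^{\alpha-\beta}$, and divide it by $\binom\alpha\beta$.

It remains to count operations. The ring $\mathcal R'$ is free over $\mathcal R$ of rank at most $(d+1)^m$, and the matrices have at most $2^m$ rows and columns.
The numerator and the denominator are computed without division. The denominator is inverted by one division by $\Delta_{S,\pi}$, followed by a geometric series
with at most $dm+1$ terms. This takes $(d+1)^{O(m)}$ operations for each of the $d^m$ vectors $\alpha$.
\end{proof}

\begin{remark}
The dependence of $m$ on $K$ cannot be improved. Every multilinear polynomial in $\lfloor\log_2K\rfloor$ variables is a sum of at most $K$ monomials, and so lies
in $\D(n,1,K)$. At any given point, its derivative in all of these variables is independent of its other derivatives. A faster algorithm would thus have to avoid storing the derivatives
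in all sets of fewer than $m$ variables.
\end{remark}

\section{Summands with few parameters}\label{sec:general}

We now prove Theorem~\ref{thm:general}. Only Lemma~\ref{lem:minors} has to be replaced.

\begin{lemma}\label{lem:param}
If $f$ is $\kappa$-parametrized and $T\neq\emptyset$, then $\dim V(f;T,j)\le(\kappa|T|^2+1)^j$.
\end{lemma}

\begin{proof}
Write $f=\Psi(x_T,z)$ with $z\in L_T^\nu$. Under the substitution used in Lemma~\ref{lem:minors}, $z$ becomes $z+\eta$, where the entries of
$\eta\in L_T[[\varepsilon]]^\nu$ have no constant term. Let $\Psi_\delta$, $\delta\in\N^\nu$, denote the Hasse derivatives of $\Psi$ in its last $\nu$ arguments. Then
\[
   \sum_\gamma f_\gamma\varepsilon^\gamma=\sum_\delta\Psi_\delta(x_T,z)\,\eta^\delta .
\]
The series $\eta^\delta$ has no term of degree less than $|\delta|$. So $V(f;T,j)$ lies in the span of the $\Psi_\delta(x_T,z)$ with $|\delta|\le j$.
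There are $\binom{\nu+j}{j}\le(\nu+1)^j$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may take $\kappa$ to be a positive integer. By the assumption on the characteristic, $w=1$. Let $t$ be the least positive integer with $2^t\ge(4\kappa t^2)^q$, and let $u=4\kappa t^2q$. Then
$t=O(q\log(2\kappa q))$, so $m=t+u$ is as stated. If $g'$ is a sum of at most $K$ $\kappa$-parametrized polynomials, then Proposition~\ref{prop:subadditive} and
Lemma~\ref{lem:param} give
\[
   \rank H_{S,\pi}(g')\le K(\kappa t^2+1)^q<(4\kappa t^2)^q\le\min\Bigl\{2^t,\binom uq\Bigr\}.
\]
By Proposition~\ref{prop:closed}, $g$ is $(t,u,q)$-deficient. Apply Theorem~\ref{thm:learn}.
\end{proof}

\begin{ex}
By Lemma~\ref{lem:schur}, a read-$k$ determinant needs at most $k^2|T|^2+1$ parameters, namely $h$ and the entries of $Z$. So it is $2k^2$-parametrized.
If $f_1,\dots,f_c$ are read-$k$ determinants and $\Phi$ is any polynomial, then $\Phi(f_1,\dots,f_c)$ is $2ck^2$-parametrized.
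\end{ex}

\begin{ex}
Let $f=\prod_jf_j^{e_j}$ be a product of any number of powers of nonzero symbolic determinants. Suppose that, for each $i$, the ranks of the coefficient matrices of $x_i$ in the $f_j$ add up
to at most $k$. Apply Lemma~\ref{lem:schur} to each factor, and merge the scalars $h_j^{e_j}$ into a single parameter. The matrices $Z_j$ have at most $k^2|T|^2$ entries in total.
So $f$ is $2k^2$-parametrized, whatever the exponents.
\end{ex}

\section{Additional examples}\label{sec:examples}

In this section we list some familiar models to which Theorem~\ref{thm:main} applies. Note that a scalar multiple of a read-$k$ determinant is again a read-$k$ determinant.

\subsection{Formulas, branching programs and depth-three circuits}

Suppose that each variable labels at most $k$ leaves of a formula, or at most $k$ edges of an algebraic branching program. The standard conversion to a determinant \cite{Valiant} places each
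label in one entry of a matrix. So the polynomial computed is a read-$k$ determinant. In a multilinear depth-three circuit, each product gate multiplies affine forms in disjoint sets of
variables, and is thus a read-once formula. This yields:

\begin{cor}
Fix $k$. Sums of $K$ read-$k$ formulas, sums of $K$ branching programs in which each variable labels at most $k$ edges, and multilinear depth-three circuits of top fan-in $K$ can be
reconstructed, as general circuits, in randomized time $n^{O(\log(2K))}$ over every field. The same holds for their limits.
\end{cor}

The summands need not share a variable order or a partition of the variables.

\subsection{Mixtures of determinantal point processes}

Let $X=\mathrm{diag}(x_1,\dots,x_n)$. The determinantal point process with ensemble matrix $L$ has generating polynomial $\det(I+XL)/\det(I+L)$ \cite{KT}. This is a read-once determinant,
whether or not $L$ is symmetric. So a mixture of $K$ such processes can be reconstructed in time $n^{O(\log(2K))}$ from exact evaluations of its generating polynomial.
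We make no claim about learning from samples.

\subsection{Newton degenerations}

Following Grochow, Mulmuley and Qiao \cite{GMQ}, the \emph{Newton degeneration} $g|_Q$ of $g$ to a face $Q$ of its Newton polytope consists of the terms of $g$ whose exponents lie on $Q$. As they observe,
if $Q$ is the face on which $v\in\Z^n$ attains its minimum $b$, then
\[
   g|_Q=\lim_{\tau\to0}\tau^{-b}g(\tau^{v_1}x_1,\dots,\tau^{v_n}x_n).
\]
They obtain small circuits for $g|_Q$ when $Q$ has a description with small coefficients. The class $\D(n,k,K)$ is invariant under these scalings, so $g|_Q\in\Dbar(n,k,K)$ whenever $g\in\D(n,k,K)$. Hence:

\begin{cor}
Let $\F$ be algebraically closed and $k$ fixed. Every Newton degeneration of a sum of $K$ read-$k$ determinants has a circuit of size $n^{O(\log(2K))}$, regardless of the coefficients needed to describe the face.
\end{cor}

We end with the questions that Theorem~\ref{thm:main} leaves open.

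\begin{question}
\noindent (1) Does every polynomial in $\Dbar(n,1,K)$ have a circuit of size $\poly(n,K)$?

\noindent (2) Can $\D(n,1,K)$ be reconstructed in time $\poly(n,K)$?

\noindent (3) Is there a quasi-polynomial algorithm whose output is itself a sum of quasi-polynomially many read-once determinants?
\end{question}

\end{document}
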